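\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\sB}{\mathscr B}
\newcommand{\sG}{\mathscr G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\fF}{\mathfrak F}
\newcommand{\bo}{\mathbf 1}
\newcommand{\vep}{\varepsilon}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\sump}{\sideset{}{'}\sum}

\begin{document}

\title[Density One for Apollonian Gaskets]{A Short Proof of the Density One Theorem for Integral Apollonian Gaskets}
\author{Claude}
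\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Bourgain and Kontorovich that a primitive integral Apollonian gasket misses only $O(N^{1-\eta})$ of the admissible integers up to $N$. The proof uses no spectral theory, expansion or strong approximation, and it gives the explicit value $\eta=10^{-5}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Density One Theorem}\

Fix an Apollonian gasket $\sG$ whose curvatures are integers with no common factor, and write $\sB\subset\Z$ for the set of these curvatures. An integer is \emph{admissible} if, for every $q\ge1$, it is congruent modulo $q$ to an element of $\sB$. We give a new proof of the following theorem of Bourgain and Kontorovich \cite{BK14}, who obtained it with an effectively computable but unspecified $\eta>0$.

\begin{thm}\label{thm:main}
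The number of admissible integers in $[1,N]$ which do not belong to $\sB$ is $O(N^{1-\eta})$, where $\eta=10^{-5}$. The implied constant is effective and depends only on $\sG$.
\end{thm}

The question goes back to Graham, Lagarias, Mallows, Wilks and Yan \cite{GLMWY03}. They found $\gg N^{1/2}$ distinct curvatures up to $N$, and conjectured that only finitely many admissible positive integers are missed; see also \cite{FS11}. Sarnak \cite{Sar07} raised the lower bound to $N(\log N)^{-1/2}$ by finding shifted binary quadratic forms whose primitive values lie in $\sB$. By using many forms at once, Bourgain and Fuchs \cite{BF11} captured a positive proportion of the integers, and Bourgain \cite{Bou12} a positive proportion of the primes. The argument of \cite{BK14} was later extended to other packings by Zhang \cite{Zha18} and by Fuchs, Stange and Zhang \cite{FSZ19}. The conjecture itself was disproved by Haag, Kertzer, Rickards and Stange \cite{HKRS24}, whose examples show that $\eta$ cannot in general exceed $1/2$. We have not tried to optimize $\eta$.

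\subsection{Methods}\

We keep the framework of \cite{Bou12,BK14}. The circle method is applied in mean square to a family of Sarnak's forms with coefficients of size at most $T$, a small power of $N$. On the minor arcs, truncated M\"obius inversion and Poisson summation lead to Kloosterman sums. Three changes remove most of the work.

\emph{The family.} In \cite{BK14,Zha18,FSZ19} the forms come from norm balls in a thin group. Their distribution is controlled by a uniform spectral gap (proved by Varj\'u in the Appendix to \cite{BK14}) and by bisector counting in infinite volume \cite{Vin14}. We start from a set of Descartes quadruples about which we need little more than a lower bound on its size, and move each quadruple a short way along two chains of tangent circles. The result is a polynomial in two free variables, so its distribution in residue classes is governed by the Chinese Remainder Theorem. A short polynomial variation of a large set of quadruples already appears in \cite[\S0]{Bou12}, where it gives upper bounds in residue classes. Our point is that two chains give the whole singular series. We weight each form by a function of its value, so no archimedean equidistribution is needed.

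\emph{The size of the major arcs.} In \cite{BK14} the major arcs have denominators up to a small power of $T$. The minor arcs then need estimates which are sharp in $T$, three ranges of denominators, and an effective Nullstellensatz. We evaluate the major arcs one form at a time, which allows denominators up to $T^{82}$. Crude bounds then suffice on the minor arcs. The price is a long singular series, whose tail is small in mean square by orthogonality.

\emph{The diagonal.} We treat pairs of forms with the same discriminant by Parseval's identity, before any Poisson summation. What remains is a simple count, of the kind in \cite[(1.3)]{Bou12}.

Besides the description of $\sB$ recalled in \S\ref{sec:quad} and elementary tools, we quote only two bounds of Weil \cite[Cor.~11.12, Thm.~11.23]{IK04}. For integers $h,m$ with $(h,q)=1$,
\begin{equation}\label{eq:W1}
\Big|\sump_{r(q)}e_q(hr+m\bar r)\Big|\le\tau(q)\,q^{1/2}.
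\end{equation}
For an odd prime $p$, and $F\in\mathbb F_p[s]$ which is not a square in $\overline{\mathbb F}_p[s]$,
\begin{equation}\label{eq:W2}
\Big|\sum_{s(p)}\leg{F(s)}p\Big|\le(\deg F-1)\,p^{1/2}.
\end{equation}

\subsection{Plan for the Paper}\

The algebra of quadruples is collected in \S\ref{sec:prelim}. In \S\ref{sec:setup} we build the family and reduce Theorem \ref{thm:main} to a major arc estimate and a minor arc estimate. After the lemmata of \S\ref{sec:lems}, the first is proved in \S\ref{sec:major} and the second in \S\S\ref{sec:diag}--\ref{sec:off}.

\subsection{Notation}\

We write $e(x)=e^{2\pi ix}$, also for complex $x$, and $e_q(x)=e(x/q)$. A primed sum runs over reduced residues, and $\bar r$ in \eqref{eq:W1} is the inverse of $r$ modulo $q$. The letter $p$ denotes a prime and $\chi$ the nontrivial character modulo $4$. The functions $\tau$ and $\omega$ count divisors and prime divisors. We use freely that $\tau(m)$, $O(1)^{\omega(m)}$ and the number of representations of $m\ge1$ as a sum of two squares are $O(m^\vep)$. Here $\vep>0$ is arbitrarily small and may change from line to line. Implied constants depend only on $\sG$ and $\vep$.

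We identify $\Z[i]$ with $\Z^2$ and put $\langle y,z\rangle=\operatorname{Re}(\bar yz)$. A Gaussian integer is \emph{primitive} if no rational prime divides it. A class in $\Z[i]/q\Z[i]$ is \emph{primitive} if no rational prime factor of $q$ divides it.

\section{Preliminaries: Quadruples and Their Lattices}\label{sec:prelim}

The results of this section are known. We include their short proofs.

\subsection{Descartes Quadruples}\label{sec:quad}\

The curvatures $a,b,c,d$ of four mutually tangent circles satisfy Descartes' equation
\begin{equation}\label{eq:D1}
2(a^2+b^2+c^2+d^2)=(a+b+c+d)^2,
\end{equation}
which can be rewritten in either of the forms
\begin{equation}\label{eq:D2}
(d-a-b-c)^2=4(ab+bc+ca),\qquad (c+d-a-b)^2=4(ab+cd).
\end{equation}
To \emph{swap} the entry $a$ is to replace it by the other root $2(b+c+d)-a$, and similarly for the other entries. By a \emph{quadruple} we mean a vector obtained by swaps and permutations from the curvatures of four mutually tangent circles which generate $\sG$. The set of all entries of quadruples is $\sB$, and any two entries of a quadruple have nonnegative sum; see \cite{GLMWY03}. Swaps preserve the greatest common divisor of the entries, which is therefore $1$.

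The circles tangent to two given ones form a chain, whose curvatures are the values of a quadratic polynomial \cite{GLMWY03}.

\begin{lem}\label{lem:chain}
Let $(a,b,c,d)$ be a quadruple, and put
$$P(t)=a+(b-a)t+(c+d)t(t-1).$$
For each $t\in\Z$, the vector $(P(t),P(t+1),c,d)$ is a quadruple, and together with $t$ it determines $(a,b,c,d)$. The polynomial $P+m$ has discriminant $4(cd-m(c+d))$.
\end{lem}

\begin{proof}
We have $P(0)=a$, $P(1)=b$ and $P(t-1)+P(t+1)=2(P(t)+c+d)$. So each step in $t$ is a swap followed by a transposition. The discriminant is $(b-a-c-d)^2-4(a+m)(c+d)$, and \eqref{eq:D2} gives the stated value.
\end{proof}

\subsection{The Lattice of a Quadruple}\

We use Sarnak's forms \cite{Sar07} as norms on sublattices of $\Z[i]$, as do Stange \cite{Sta18} and Kocik \cite{Koc20}.

\begin{lem}\label{lem:lattice}
Let $v=(a,b,c,d)$ be a quadruple with $a\ne0$. There are $z_1,z_2\in\Z[i]$ with
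\begin{equation}\label{eq:basis}
\operatorname{Im}(\bar z_1z_2)=a,\quad |z_1|^2=a+b,\quad |z_2|^2=a+c,\quad |z_1+z_2|^2=a+d.
\end{equation}
Fix such a pair, and let $\Lambda_v=\Z z_1+\Z z_2$, a lattice of index $|a|$ in $\Z[i]$.
\begin{enumerate}
\item If $z\in\Lambda_v$ is primitive, then $|z|^2-a\in\sB$ and $\Lambda_v=\Z z+a\Z[i]$.
\item If $p\mid a$, then the image of $\Lambda_v$ modulo $p$ is a line, spanned by a vector whose norm is prime to $p$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:D2}, the number $B=(d-a-b-c)/2$ is an integer and $(a+b)(a+c)=B^2+a^2$. In particular $a+b>0$. Write $(B+ia)/(a+b)=z_2/z_1$ in lowest terms in $\Z[i]$. Then
$$(a+b,\ B+ia,\ a+c)=\lambda\,(|z_1|^2,\ \bar z_1z_2,\ |z_2|^2)$$
for a positive rational $\lambda$. The products $\bar z_jz_k$ generate the unit ideal, so $\lambda$ is an integer. It divides $a,b,c,B$ and hence $d$. So $\lambda=1$, which gives \eqref{eq:basis}.

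Call a basis $(y_1,y_2)$ of $\Lambda_v$ good if $(a,|y_1|^2-a,|y_2|^2-a,|y_1+y_2|^2-a)$ is a quadruple. Passing to $(y_2,y_1)$ or $(-y_1,y_1+y_2)$ permutes these entries. Passing to $(y_1,-y_2)$ swaps the last one, by the parallelogram law. These moves generate $\mathrm{GL}_2(\Z)$, so every basis is good. A primitive $z\in\Lambda_v$ belongs to a basis, whence $|z|^2-a\in\sB$. Also $\Z z+a\Z[i]$ lies in $\Lambda_v$ and has index $|a|$ in $\Z[i]$. This proves (1).

If $p\mid a$, the image of $\Lambda_v$ modulo $p$ is a proper subspace. One of the three norms in \eqref{eq:basis} is prime to $p$, which proves (2).
\end{proof}

Suppose $a>0$, and let $p^k$ exactly divide $a$. By (2), the image of $\Lambda_v$ modulo $p^k$ is cyclic of order $p^k$. It thus contains $p^k(1-p^{-1})$ of the $p^{2k}(1-p^{-2})$ primitive classes. Hence the proportion of primitive classes modulo any multiple of $a$ which lie in $\Lambda_v$ is $1/\psi(a)$, where
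\begin{equation}\label{eq:psi}
\psi(a):=a\prod_{p\mid a}(1+p^{-1})\ll a^{1+\vep}.
\end{equation}

\subsection{Local Obstructions}\

We use admissibility only through the next lemma. For complete descriptions of the obstructions, see \cite{Fuc11,HKRS24}.

\begin{lem}\label{lem:adm}
Every quadruple has exactly two odd entries. If $n$ is admissible, then
\begin{enumerate}
\item every quadruple has an odd entry $a$ with $n+a\equiv1,2$ or $5\pmod 8$;
\item if $a\in\sB$ and $3\nmid a$, then $3\nmid n+a$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:D1} the number of odd entries is even. It is not $0$, and it is not $4$ because $8$ is not a square modulo $16$. For the rest we may assume $n\in\sB$.

If $d$ is odd, then $ab+bc+ca$ is even, so $4\mid a+b+c-d$ by \eqref{eq:D2}. Swapping $d$ therefore preserves it modulo $8$. So all quadruples have the same pair of odd entries modulo $8$, and it suffices to check (1) for one quadruple. Take one of the form $(a,n,c,d)$ with $a$ odd. By \eqref{eq:basis}, $n+a=|z_1|^2$ with $2\nmid z_1$, and (1) follows.

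If $k\ge1$ entries of a quadruple are prime to $3$, then $2k\equiv(a+b+c+d)^2\pmod3$. This forces $k\in\{2,3\}$, and forces these $k$ entries to be congruent modulo $3$. A swap retains at least one of them. So all elements of $\sB$ prime to $3$ are congruent modulo $3$, which gives (2).
\end{proof}

\section{Setup and Outline of the Proof}\label{sec:setup}

\subsection{The Family and Its Exponential Sum}\

Let $N$ be large, and set
\begin{equation}\label{eq:par}
H=\lfloor N^{1/34000}\rfloor,\qquad T=10H^{34},\qquad Q=T^{82},\qquad\text{so that}\quad N\asymp T^{1000}.
\end{equation}
Let $\cV$ be the set of quadruples $v_0=(a_0,b_0,c_0,d_0)$ with entries in $[1,H^{30}]$, with $a_0,b_0$ odd, and with $c_0\le d_0$. For $v_0\in\cV$ define
\begin{align*}
c(s)&:=c_0+(d_0-c_0)s+(a_0+b_0)s(s-1),\\
a(s,t)&:=a_0+(b_0-a_0)t+\big(c(s)+c(s+1)\big)t(t-1),\\
v_{s,t}&:=\big(a(s,t),\,a(s,t+1),\,c(s),\,c(s+1)\big).
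\end{align*}
By two applications of Lemma \ref{lem:chain}, $v_{s,t}$ is a quadruple, and $v_0\mapsto v_{s,t}$ is injective for fixed $s,t$. The first entry $a(s,t)$ is odd. For $s,t\ge1$ all entries are positive, since $c(s)\ge c_0$ and $c(s+1)\ge a_0$. For $1\le s,t\le H$ they are at most $T$. Our family is the multiset
$$\fF:=\{v_{s,t}:\ v_0\in\cV,\ 1\le s,t\le H\}.$$
We write $\E$ for the average over $v\in\fF$. The first entries of $v$ and $v'$ are always called $a$ and $a'$.

Define
$$\cR_v(n):=\psi(a)\,\#\{z\in\Lambda_v\text{ primitive}:\ |z|^2-a=n\},\qquad \cR(n):=\E\,\cR_v(n).$$
By Lemma \ref{lem:lattice}, $\cR$ is supported on $\sB$. The associated exponential sum is
$$\widehat\cR(\theta):=\sum_n\cR(n)\,e^{-2\pi n/N}e(n\theta),$$
and a hat has the same meaning on other functions of $n$.

\subsection{Reduction to Major and Minor Arcs}\

Let $\mathfrak M\subset\mathbb R/\Z$ be the union of the arcs $|\theta-r/q|\le Q/N$ with $q\le Q$ and $(r,q)=1$. These are disjoint, since $2Q^3<N$. Let $\mathfrak m$ be the complement of $\mathfrak M$, and put
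$$\cM(n):=\int_{\mathfrak M}\widehat\cR(\theta)e(-n\theta)\,d\theta,\qquad \cE(n):=\int_{\mathfrak m}\widehat\cR(\theta)e(-n\theta)\,d\theta.$$
Then $e^{-2\pi n/N}\cR(n)=\cM(n)+\cE(n)$.

\begin{thm}\label{thm:major}
We have $|\cM(n)|\ge H^{-1/20}$ for all but $O(N^{1+\vep}H^{-2/5})$ of the admissible $n\in(N/2,N]$.
\end{thm}

\begin{thm}\label{thm:minor}
We have $\sum_n|\cE(n)|^2\ll N^{1+\vep}H^{-1}$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorems \ref{thm:major} and \ref{thm:minor}]
If $n\notin\sB$, then $|\cE(n)|=|\cM(n)|$. So the number of admissible $n\in(N/2,N]$ outside $\sB$ is
$$\ll N^{1+\vep}H^{-2/5}+H^{1/10}\sum_n|\cE(n)|^2\ll N^{1-1/85000+\vep}.$$
Now sum over dyadic ranges.
\end{proof}

\subsection{Covering the Minor Arcs}\

For $q\le\sqrt N$, let $I_q$ be the interval $|\beta|\le1/(q\sqrt N)$, with the part $|\beta|\le Q/N$ removed if $q\le Q$. Define a measure $\nu$ on $\mathbb R/\Z$ by
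$$\int F\,d\nu:=\sum_{q\le\sqrt N}\ \sump_{r(q)}\int_{I_q}F\Big(\frac rq+\beta\Big)d\beta.$$
Then
\begin{equation}\label{eq:nu}
\bo_{\mathfrak m}\,d\theta\le d\nu\le2\,d\theta.
\end{equation}
The first inequality is Dirichlet's approximation theorem. For the second, two distinct fractions $r/q$ and $r'/q'$ differ by at least $1/(qq')$, which is at least the radius of either arc. So an irrational $\theta$ lies in at most one arc centered on each side of it.

By Parseval's identity and \eqref{eq:nu},
\begin{equation}\label{eq:split}
\sum_n|\cE(n)|^2\le\int|\widehat\cR|^2d\nu=\E_v\E_{v'}\int\widehat\cR_v\,\overline{\widehat\cR_{v'}}\,d\nu=\cI^{(=)}+\cI^{(\ne)},
\end{equation}
where $\cI^{(=)}$ collects the pairs with $a=a'$ and $\cI^{(\ne)}$ those with $a\ne a'$. These are bounded in Propositions \ref{prop:diag} and \ref{prop:off}.

\section{Some Lemmata}\label{sec:lems}

\subsection{Counting Statements}\

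We need the number of quadruples to grow with some exponent greater than $1$. The true exponent exceeds $1.3$, by work of Boyd \cite{Boy82}. The following weaker bound has a quick proof, in the spirit of the averaging arguments of \cite{Boy70}.

\begin{lem}\label{lem:growth}
For large $Y$, there are $\gg Y^{7/6}$ quadruples with entries in $[1,Y]$. In particular, $|\cV|\gg H^{35}$.
\end{lem}

\begin{proof}
Consider quadruples with positive entries and a unique largest entry, which we call the height. Fix one as a root; it can be obtained from any quadruple by repeatedly swapping the least entry. If $(a,b,c,d)$ has height $d$, then swapping $a$, $b$ or $c$ gives three children, whose heights are the new entries $a^*,b^*,c^*\in(d,6d)$. A child determines its parent, by swapping the largest entry. So the descendants of the root form a ternary tree of distinct quadruples.

Put $\sigma=a+b+c<3d$. Then $a^*=2(d+\sigma)-3a$, and similarly for $b^*$ and $c^*$. Expanding, and using $ab+bc+ca=(d-\sigma)^2/4$, we get
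$$a^*b^*c^*=\tfrac14(2d+2\sigma)(5d-\sigma)^2-27abc\le\tfrac14(4d)^3=16d^3$$
by the inequality of arithmetic and geometric means. The same inequality now gives
$$(a^*)^{-7/6}+(b^*)^{-7/6}+(c^*)^{-7/6}\ge3\,(16d^3)^{-7/18}\ge d^{-7/6},$$
because $3^9>2^{14}$. Start from the root, and keep replacing any quadruple of height at most $Y/6$ by its children. The sum of $(\text{height})^{-7/6}$ never decreases, and the process ends with all heights in $(Y/6,Y]$. So it ends with $\gg Y^{7/6}$ quadruples. For $Y=H^{30}$, each of them has a permutation in $\cV$, by Lemma \ref{lem:adm}.
\end{proof}

\begin{lem}\label{lem:mult}
For any lattice $\Lambda\subset\Z[i]$ of index $D$, we have $\E\,\bo_{\{\Lambda_v=\Lambda\}}\ll1/(DH)$.
\end{lem}

\begin{proof}
By \eqref{eq:basis}, a quadruple $v\in\fF$ with $\Lambda_v=\Lambda$ is determined by a basis of $\Lambda$ lying in the disk $|z|^2\le2T$. If this disk contains a basis, then it contains $O(T/D)$ points of $\Lambda$, since the fundamental parallelograms at these points lie in the disk of three times the radius. Given the longer vector $z$ of a basis, the shorter is determined up to sign and multiples of $z$, so it has $O(1)$ possible values. Thus there are $O(T/D)$ possible quadruples $v$. For fixed $s,t$, each arises from at most one $v_0$. The average is therefore $\ll T/(D|\cV|)\ll1/(DH)$.
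\end{proof}

\subsection{Local Densities}\

Let $v=(a,b,c,d)$ be a quadruple with $a$ odd and positive. Let $\Omega_v(q)$ be the set of primitive classes in the image of $\Lambda_v$ modulo $q$, and put
$$S_v(r/q):=\frac1{|\Omega_v(q)|}\sum_{z\in\Omega_v(q)}e_q\big(r(|z|^2-a)\big),\qquad g_q(v,n):=\sump_{r(q)}S_v(r/q)\,e_q(-rn).$$
The numbers $g_q=g_q(v,n)$ are real, and are multiplicative in $q$ by the Chinese Remainder Theorem.

\begin{lem}\label{lem:g}
We have $g_q=0$ if $q$ is divisible by $16$ or by the square of an odd prime. Moreover
\begin{equation}\label{eq:g2}
1+g_2+g_4+g_8=\tfrac83\,\bo_{\{n+a\equiv1,2,5\ (8)\}}.
\end{equation}
For odd $p$ we have $1+g_p\ge0$ and
\begin{equation}\label{eq:gp}
g_p=\begin{cases}\dfrac{\chi(p)}{p+\chi(p)}\big(p\,\bo_{\{p\mid n+a\}}-1\big)&\text{if }p\nmid a,\\[3mm]
\dfrac p{p-1}\Big(\bo_{\{p\nmid n\}}+\leg{An}p\Big)-1&\text{if }p\mid a,\end{cases}
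\end{equation}
where $A$ is any one of $b,c,d$ which is prime to $p$.
\end{lem}

\begin{proof}
Let $q=p^k$, with $k\ge2$ if $p$ is odd and $k\ge4$ if $p=2$. For $y\in\Lambda_v$, translation by $p^{k-1}y$ (by $2^{k-2}y$ if $p=2$) permutes $\Omega_v(q)$. It multiplies the summand of $S_v$ by $e_p(2r\langle y,z\rangle)$ (by $e_2(\langle y,z\rangle)$ if $p=2$). For each $z$ this is a nontrivial character of $y\in\Lambda_v/p\Lambda_v$. Indeed, if $p\nmid a$ then $y$ takes all values modulo $p$, and if $p\mid a$ we may take $y=z$, by Lemma \ref{lem:lattice}(2). Averaging over $y$ gives $S_v(r/q)=0$.

By orthogonality, $\sum_{\ell\mid q}g_\ell$ is $q$ times the proportion of $z\in\Omega_v(q)$ with $|z|^2\equiv n+a\pmod q$. The primitive classes modulo $8$ have norms $1$, $2$ and $5$ equally often, which gives \eqref{eq:g2}. Among the $p^2-1$ nonzero classes modulo an odd $p$, the norm takes each nonzero value $p-\chi(p)$ times, and vanishes $(1+\chi(p))(p-1)$ times. This gives the first case of \eqref{eq:gp}. If $p\mid a$, then by \eqref{eq:basis} and Lemma \ref{lem:lattice}(2), $\Omega_v(p)$ consists of the nonzero multiples of a vector of norm $A$. This gives the second case.
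\end{proof}

Since $\Omega_v(2^k)$ does not depend on $v$, the lemma shows that $g_q(v,n)$ depends only on $v$ and $n$ modulo $q$. It also shows that
\begin{equation}\label{eq:gbound}
g_q(v,n)\ll2^{\omega(q)}\,\frac{(q^\flat,\,a(a+n))}q,
\end{equation}
where $q^\flat$ is the product of the odd primes dividing $q$.

\subsection{Averages Along the Two Chains}\

Fix $v_0\in\cV$ and $1\le n\le N$. All bounds in this subsection are uniform in both. We first note that
\begin{equation}\label{eq:nonconst}
\text{for each odd $p$ there is an $s$ such that $a(s,t)\in\mathbb F_p[t]$ is not constant.}
\end{equation}
Otherwise $a_0\equiv b_0\pmod p$, and
$$c(s)+c(s+1)=c_0+d_0+2(d_0-c_0)s+2(a_0+b_0)s^2$$
vanishes modulo $p$ for all $s$. Then $p$ divides every entry of $v_0$, which is impossible.

\begin{lem}\label{lem:abs}
For all integers $q,L\ge1$,
$$\frac1{L^2}\sum_{1\le s,t\le L}|g_q(v_{s,t},n)|\ll32^{\omega(q)}\Big(\frac1q+\frac1L\Big).$$
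\end{lem}

\begin{proof}
The polynomial $F(s,t)=a(s,t)(a(s,t)+n)$ has degree at most $4$ in each variable. By \eqref{eq:nonconst}, it is nonzero modulo every odd prime. Let $\ell\mid q^\flat$. Sort the values of $s$ by the product $m$ of those $p\mid\ell$ for which $F(s,\cdot)$ is the zero polynomial modulo $p$. Given $m$, the variable $s$ lies in at most $4^{\omega(m)}$ classes modulo $m$. Given $s$, the condition $\ell\mid F(s,t)$ confines $t$ to at most $4^{\omega(\ell/m)}$ classes modulo $\ell/m$. So the proportion of pairs with $\ell\mid F(s,t)$ is at most
$$4^{\omega(\ell)}\sum_{m\mid\ell}\Big(\frac1m+\frac1L\Big)\Big(\frac m\ell+\frac1L\Big)\le8^{\omega(\ell)}\Big(\frac1\ell+\frac3L\Big).$$
Multiply by $\ell$ and sum over $\ell\mid q^\flat$. This shows that $(q^\flat,F(s,t))$ has average at most $16^{\omega(q)}(1+3q/L)$, and \eqref{eq:gbound} finishes the proof.
\end{proof}

The function $g_q(v_{s,t},n)$ has period $q$ in $s$ and in $t$. By the Chinese Remainder Theorem, its complete average
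$$\gamma_q:=\frac1{q^2}\sum_{1\le s,t\le q}g_q(v_{s,t},n)$$
is multiplicative in $q$. Put $\Delta:=2a_0b_0(a_0+b_0)\,n(n+a_0)(n+b_0)$, so that $1\le\Delta\le N^4$.

\begin{lem}\label{lem:gamma}
We have $\gamma_p\ll p^{-1}$ for all $p$, and $\gamma_p\ll p^{-3/2}$ if $p\nmid\Delta$. If $n$ is admissible, then every Euler factor $\sum_{k\ge0}\gamma_{p^k}$ exceeds an absolute constant $\kappa>0$.
\end{lem}

\begin{proof}
The first bound is Lemma \ref{lem:abs} with $q=L=p$.

Let $p\nmid\Delta$. Since $p\nmid n$, the two cases of \eqref{eq:gp} combine to give
$$g_p=\frac{\chi(p)}{p+\chi(p)}\big(p\,\bo_{\{p\mid a+n\}}-1\big)+\bo_{\{p\mid a\}}\Big(\leg{An}p+O(p^{-1})\Big).$$
Fix $s$, and write $c=c(s)$ and $d=c(s+1)$. For $m\in\{0,n\}$, the polynomial $a(s,t)+m$ in $t$ has constant term $a_0+m\not\equiv0\pmod p$, and so has at most two roots. Hence $\sum_{t(p)}g_p\ll1$. For all but at most six classes $s$ we have $p\nmid cd(c+d)$. In that case the number of roots is $1+\leg{cd-m(c+d)}p$ by Lemma \ref{lem:chain}, and we may take $A=c$. Summing over $t$ and then over $s$ gives
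$$p^2\gamma_p=\sum_{s(p)}\left[\chi(p)\leg{cd-n(c+d)}p+\leg{cn}p+\leg{dn}p\right]+O(1).$$
As polynomials in $s$, both $c$ and $d$ are quadratic with discriminant $4a_0b_0\not\equiv0$, so they are not squares in $\overline{\mathbb F}_p[s]$. By \eqref{eq:D2},
$$4\big(cd-n(c+d)\big)=(c+d-a_0-b_0-2n)^2-4(n+a_0)(n+b_0).$$
This is the square of a quadratic minus a nonzero constant. It is not a square, since if $F_1^2-F_2^2$ is a nonzero constant then $F_1\pm F_2$ are both constant. So \eqref{eq:W2} gives $\gamma_p\ll p^{-3/2}$.

Now let $n$ be admissible. By Lemma \ref{lem:g}, each Euler factor is an average of nonnegative terms. We have $a(s,t)\equiv a_0$ or $b_0\pmod8$ when $t\equiv0$ or $1\pmod 8$, respectively. So the factor at $2$ is at least $1/3$, by \eqref{eq:g2} and Lemma \ref{lem:adm}(1). For odd $p$, \eqref{eq:nonconst} shows that $a(s,t)$ takes at least $(p+1)/2$ values modulo $p$. One of them differs from both $0$ and $-n$; for $p=3$ this uses Lemma \ref{lem:adm}(2). At that value $1+g_p\ge1/2$, so $1+\gamma_p\ge1/(2p^2)$. Together with $\gamma_p\ll p^{-1}$, this proves the last claim.
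\end{proof}

\subsection{A Kloosterman Sum}\

Let $\Lambda\subset\Z[i]$ be any lattice of index $D$. Its dual $\Lambda^\vee$ with respect to $\langle\cdot,\cdot\rangle$ contains $\Z[i]$ with index $D$. For $k\in\Lambda^\vee$ put
$$\cS_\Lambda(q,r;k):=\frac1{q^2}\sum_{z\in\Lambda/q\Lambda}e_q\big(r|z|^2+\langle k,z\rangle\big).$$
Given a second lattice $\Lambda'\subset\Z[i]$ of index $D'$ and an integer $h$, put
$$\cK(q):=\sup_{k\in\Lambda^\vee,\ k'\in(\Lambda')^\vee}\Big|\sump_{r(q)}\cS_\Lambda(q,r;k)\,\overline{\cS_{\Lambda'}(q,r;k')}\,e_q(hr)\Big|.$$
Such sums are evaluated in detail in \cite{Bou12,BK14}. We can afford to lose powers of $D$ and $D'$.

\begin{lem}\label{lem:kl}
If $h\ne0$ and $D,D',|h|\le N$, then $\sum_{q\le N}q^{1/2}\,\cK(q)\ll DD'N^\vep$.
\end{lem}

\begin{proof}
Write $q=q_1q_2$, where $q_2$ is the largest divisor of $q$ prime to $2DD'h$. By the Chinese Remainder Theorem, the sum over $r$ is a product of sums of the same shape modulo $q_1$ and $q_2$, with $k,k'$ replaced by integer multiples. So $\cK(q)\le\cK(q_1)\cK(q_2)$.

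For $(r,q_1)=1$, squaring and differencing gives
$$|\cS_\Lambda(q_1,r;k)|^2\le q_1^{-2}\,\#\{y\in\Lambda/q_1\Lambda:\ 2\langle y,\Lambda\rangle\subset q_1\Z\}\le4D^2q_1^{-2},$$
because twice the Gram matrix of $\Lambda$ has determinant $4D^2$. Thus $\cK(q_1)\le4DD'/q_1$.

Modulo $q_2$ we may identify $\Lambda$ with $\Z[i]$, and $\langle k,\cdot\rangle$ with $\langle k_0,\cdot\rangle$ for some $k_0\in\Z[i]$. Completing the square in both coordinates gives
$$\cS_\Lambda(q_2,r;k)=\chi(q_2)\,q_2^{-1}\,e_{q_2}\big(-\overline{4r}\,|k_0|^2\big),$$
and likewise for $\Lambda'$. So $\cK(q_2)\le\tau(q_2)q_2^{-3/2}$ by \eqref{eq:W1}. Altogether,
$$\sum_{q\le N}q^{1/2}\cK(q)\le4DD'\prod_{p\mid2DD'h}(1-p^{-1/2})^{-1}\sum_{q_2\le N}\frac{\tau(q_2)}{q_2}\ll DD'N^\vep,$$
as claimed.
\end{proof}

\section{Major Arcs}\label{sec:major}

We begin with a single lattice.

\begin{lem}\label{lem:arc}
For $v\in\fF$, $q\le Q$, $(r,q)=1$ and $|\beta|\le Q/N$,
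$$\widehat\cR_v\Big(\frac rq+\beta\Big)=\frac6\pi\cdot\frac{S_v(r/q)}{2\pi(N^{-1}-i\beta)}+O\big(T^2Q^3N^{1/2+\vep}\big).$$
In particular, $\widehat\cR(0)\ll N$.
\end{lem}

\begin{proof}
By M\"obius inversion, the number of primitive $z$ with $|z|^2\le x$ in a given primitive class modulo $m$ is
$$\sum_{u\le\sqrt x,\ (u,m)=1}\mu(u)\Big(\frac{\pi x}{u^2m^2}+O\Big(\frac{\sqrt x}u\Big)\Big)=C_mx+O\big(\sqrt x\log(2+x)\big).$$
The constant $C_m$ does not depend on the class, so it equals $C_1=6/\pi$ divided by the number of primitive classes. Take $m=aq$. There are at most $aq^2$ primitive classes contained in $\Lambda_v$. They form a proportion $1/\psi(a)$ of all primitive classes, and they map onto $\Omega_v(q)$ with fibers of equal size. Hence
$$\Phi(x):=\psi(a)\sum_{\substack{z\in\Lambda_v\text{ primitive}\\|z|^2\le x}}e_q\big(r(|z|^2-a)\big)=\frac6\pi S_v(r/q)\,x+O\big(T^{2+\vep}Q^2\sqrt x\log(2+x)\big).$$
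With $w=\beta+i/N$ we have $\widehat\cR_v(r/q+\beta)=e(-aw)\int_0^\infty e(xw)\,d\Phi(x)$. Integrate the error term by parts, and use $|w|\ll Q/N$ and $e(-aw)=1+O(T|w|)$.
\end{proof}

Put $G_q(n):=\E\,g_q(v,n)$. The major arcs have measure at most $2Q^3/N$, and $T^2Q^6N^{-1/2}\asymp T^{-6}$ by \eqref{eq:par}. So Lemma \ref{lem:arc} gives
\begin{equation}\label{eq:M}
\cM(n)=\frac6\pi\,J(n)\sum_{q\le Q}G_q(n)+O(T^{-5}),\qquad J(n):=\int_{-Q}^Q\frac{e(-\xi n/N)}{2\pi(1-i\xi)}\,d\xi.
\end{equation}
For $N/2<n\le N$, Fourier inversion and an integration by parts give $J(n)=e^{-2\pi n/N}+O(1/Q)\asymp1$. We split the singular series at $q=\sqrt H$.

\begin{prop}\label{prop:head}
For every admissible $n\in[1,N]$, we have $\sum_{q\le\sqrt H}G_q(n)\gg N^{-\vep}$.
\end{prop}

\begin{proof}
Fix $v_0\in\cV$. For $q\le H$, each class modulo $q$ contains a proportion $q^{-2}(1+O(q/H))$ of the pairs $1\le s,t\le H$. By Lemma \ref{lem:abs} with $L=q$,
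$$\sum_{q\le\sqrt H}\frac1{H^2}\sum_{1\le s,t\le H}g_q(v_{s,t},n)=\sum_{q\le\sqrt H}\gamma_q+O(N^\vep H^{-1/2}).$$
Taking Euler products and using Lemmas \ref{lem:g} and \ref{lem:gamma}, we find
$$\sum_{q\ge1}q^{1/4}|\gamma_q|\ll O(1)^{\omega(\Delta)}\ll N^\vep,\qquad\sum_{q\ge1}\gamma_q\gg\kappa^{\omega(\Delta)}\gg N^{-\vep}.$$
By the first bound, the terms with $q>\sqrt H$ contribute $O(N^\vep H^{-1/8})$ to the second sum. So the claim holds for each $v_0$, and we average over $v_0$.
\end{proof}

\begin{prop}\label{prop:tail}
We have
$$\sum_{1\le n\le N}\Big|\sum_{\sqrt H<q\le Q}G_q(n)\Big|^2\ll N^{1+\vep}H^{-1/2}.$$
\end{prop}

\begin{proof}
In this range $G_q(n)\ll N^\vep H^{-1/2}$, by Lemma \ref{lem:abs} with $L=H$. The frequencies of $G_q$ are reduced fractions with denominator $q$. So for $q\ne q'$, the product $G_qG_{q'}$ sums to zero over any $qq'$ consecutive integers. The cross terms therefore contribute $O(Q^4)=O(N^{1/3})$. By \eqref{eq:gbound}, the remaining terms contribute
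$$\ll N^\vep H^{-1/2}\sum_{q\le Q}\sum_{n\le N}|G_q(n)|\ll N^\vep H^{-1/2}\ \E\sum_{q\le Q}\frac{(q,a)}q\sum_{n\le N}(q,n+a).$$
The inner sum is at most $2N\tau(q)$, and $\sum_{q\le Q}(q,a)/q\ll\tau(a)\log Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:major}]
By Proposition \ref{prop:tail}, the sum over $\sqrt H<q\le Q$ exceeds $H^{-1/20}$ in absolute value for only $O(N^{1+\vep}H^{-2/5})$ integers $n\in[1,N]$. For all other admissible $n\in(N/2,N]$, Proposition \ref{prop:head} and \eqref{eq:M} give $|\cM(n)|\gg N^{-\vep}$. This exceeds $H^{-1/20}$ when $\vep$ is small and $N$ is large.
\end{proof}

\section{Minor Arcs I: Case \texorpdfstring{$a=a'$}{a = a'}}\label{sec:diag}

\begin{prop}\label{prop:diag}
We have $\cI^{(=)}\ll N^{1+\vep}H^{-1}$.
\end{prop}

\begin{proof}
For $1\le m\le T$, let $\cR^{(m)}:=\E\,\bo_{\{a=m\}}\cR_v$, so that $\cR=\sum_m\cR^{(m)}$. By Lemma \ref{lem:lattice}(1), the lattice $\Lambda_v$ is determined by $a$ and any one of its primitive elements. So Lemma \ref{lem:mult} and \eqref{eq:psi} give
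$$\cR^{(m)}(n)=\psi(m)\sum_{\substack{z\text{ primitive}\\|z|^2=n+m}}\E\,\bo_{\{\Lambda_v=\Z z+m\Z[i]\}}\ll\frac{(N+|n|)^\vep}H.$$
Thus $e^{-2\pi n/N}\cR^{(m)}(n)\ll N^\vep/H$ for all $n$. By \eqref{eq:nu} and Parseval's identity,
$$\cI^{(=)}=\sum_m\int\big|\widehat{\cR^{(m)}}\big|^2d\nu\le2\sum_m\sum_n\big(e^{-2\pi n/N}\cR^{(m)}(n)\big)^2\ll\frac{N^\vep}H\,\widehat\cR(0).$$
Finally, $\widehat\cR(0)\ll N$ by Lemma \ref{lem:arc}.
\end{proof}

\section{Minor Arcs II: Case \texorpdfstring{$a\ne a'$}{a and a' distinct}}\label{sec:off}

Here we bound each pair $v,v'$ separately. We first ignore primitivity. For a lattice $\Lambda\subset\Z[i]$, put
$$\Theta_\Lambda(\theta):=\sum_{z\in\Lambda}e\big(|z|^2(\theta+i/N)\big).$$

\begin{lem}\label{lem:theta}
Let $\Lambda,\Lambda'\subset\Z[i]$ have indices $D,D'\le N$, and let $h$ be an integer with $0<|h|\le N$. Then
$$\int\Theta_\Lambda(\theta)\,\overline{\Theta_{\Lambda'}(\theta)}\,e(h\theta)\,d\nu\ll DD'N^{1+\vep}Q^{-1/2}.$$
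\end{lem}

\begin{proof}
Let $q\le\sqrt N$, $\beta\in I_q$ and $w=\beta+i/N$. Poisson summation on each coset of $q\Lambda$ gives
$$\Theta_\Lambda\Big(\frac rq+\beta\Big)=\frac1w\sum_{k\in\Lambda^\vee}\lambda_k\,\cS_\Lambda(q,r;k),\qquad\lambda_k:=\frac i{2D}\,e\Big(-\frac{|k|^2}{4q^2w}\Big).$$
Since $Nq^2|w|^2\le2$, we have
$$2D\,|\lambda_k|=\exp\Big(-\frac{\pi|k|^2}{2Nq^2|w|^2}\Big)\le e^{-\pi|k|^2/4}.$$
As $\Lambda^\vee$ is a union of $D$ cosets of $\Z[i]$, it follows that $\sum_k|\lambda_k|\ll1$. The same holds for $\Lambda'$. The $\lambda_k$ do not depend on $r$, so summing over $r$ first bounds the integral by a constant times
$$\sum_{q\le\sqrt N}\cK(q)\int_{I_q}\frac{d\beta}{\beta^2+N^{-2}}.$$
The last integral is at most $\pi N$, and at most $2N/Q$ if $q\le Q$. For every $q$ it is therefore $O(N(q/Q)^{1/2})$. Now apply Lemma \ref{lem:kl}.
\end{proof}

\begin{prop}\label{prop:off}
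If $v,v'\in\fF$ and $a\ne a'$, then $\int\widehat\cR_v\overline{\widehat\cR_{v'}}\,d\nu\ll N^{1+\vep}T^{-1}$. Hence $\cI^{(\ne)}\ll N^{1+\vep}T^{-1}$.
\end{prop}

\begin{proof}
Let $\Theta_v^*$ be the part of $\Theta_{\Lambda_v}$ coming from primitive $z$. Then
$$\widehat\cR_v(\theta)=\psi(a)\,e^{2\pi a/N}e(-a\theta)\,\Theta_v^*(\theta).$$
Since $\psi(a)\psi(a')\ll T^{2+\vep}$, it suffices to show, with $h=a'-a$, that
\begin{equation}\label{eq:goal}
\int\Theta_v^*\,\overline{\Theta_{v'}^*}\,e(h\theta)\,d\nu\ll N^{1+\vep}T^{-3}.
\end{equation}
Put $U=T^6$ and
$$\Theta_v^U:=\sum_{u\le U}\mu(u)\,\Theta_{\Lambda_v\cap u\Z[i]}.$$
The constant term of $\Theta_v^*-\Theta_v^U$ is $O(U)$. For $m\ge1$, the coefficient of $e(m(\theta+i/N))$ is $O(m^\vep)$, and by M\"obius inversion it vanishes unless $u^2\mid m$ for some $u>U$. So in $L^2(\mathbb R/\Z)$,
$$\|\Theta_v^*-\Theta_v^U\|^2\ll U^2+N^\vep\sum_{u>U}\sum_{j\ge1}e^{-u^2j/N}\ll\frac{N^{1+\vep}}U,\qquad\|\Theta_v^*\|^2\ll N^{1+\vep}.$$
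By \eqref{eq:nu} and Cauchy--Schwarz, replacing $\Theta^*_v,\Theta^*_{v'}$ by $\Theta^U_v,\Theta^U_{v'}$ changes the integral in \eqref{eq:goal} by $O(N^{1+\vep}U^{-1/2})=O(N^{1+\vep}T^{-3})$.

We are left with $U^2$ pairs of lattices, each of index at most $TU^2$. By Lemma \ref{lem:theta}, they contribute
$$\ll U^2\,(TU^2)^2\,N^{1+\vep}Q^{-1/2}=N^{1+\vep}\,T^{38-41}.$$
This proves \eqref{eq:goal}.
\end{proof}

Inserting Propositions \ref{prop:diag} and \ref{prop:off} into \eqref{eq:split} proves Theorem \ref{thm:minor}, and with it Theorem \ref{thm:main}.

\begin{thebibliography}{GLMWY03}

\bibitem[Bou12]{Bou12} J. Bourgain, \emph{Integral Apollonian circle packings and prime curvatures}, J. Anal. Math. \textbf{118} (2012), 221--249. Numbering as in arXiv:1105.5127.

\bibitem[BF11]{BF11} J. Bourgain and E. Fuchs, \emph{A proof of the positive density conjecture for integer Apollonian circle packings}, J. Amer. Math. Soc. \textbf{24} (2011), 945--967.

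\bibitem[BK14]{BK14} J. Bourgain and A. Kontorovich, \emph{On the local-global conjecture for integral Apollonian gaskets}, with an appendix by P. P. Varj\'u, Invent. Math. \textbf{196} (2014), 589--650; arXiv:1205.4416.

\bibitem[Boy70]{Boy70} D. W. Boyd, \emph{Lower bounds for the disk packing constant}, Math. Comp. \textbf{24} (1970), 697--704.

\bibitem[Boy82]{Boy82} D. W. Boyd, \emph{The sequence of radii of the Apollonian packing}, Math. Comp. \textbf{39} (1982), 249--254.

\bibitem[Fuc11]{Fuc11} E. Fuchs, \emph{Strong approximation in the Apollonian group}, J. Number Theory \textbf{131} (2011), 2282--2302.

\bibitem[FS11]{FS11} E. Fuchs and K. Sanden, \emph{Some experiments with integral Apollonian circle packings}, Exp. Math. \textbf{20} (2011), 380--399.

\bibitem[FSZ19]{FSZ19} E. Fuchs, K. E. Stange and X. Zhang, \emph{Local-global principles in circle packings}, Compos. Math. \textbf{155} (2019), 1118--1170.

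\bibitem[GLMWY03]{GLMWY03} R. L. Graham, J. C. Lagarias, C. L. Mallows, A. R. Wilks and C. H. Yan, \emph{Apollonian circle packings: number theory}, J. Number Theory \textbf{100} (2003), 1--45.

\bibitem[HKRS24]{HKRS24} S. Haag, C. Kertzer, J. Rickards and K. E. Stange, \emph{The local-global conjecture for Apollonian circle packings is false}, Ann. of Math. (2) \textbf{200} (2024), 749--770.

\bibitem[IK04]{IK04} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. \textbf{53}, 2004.

\bibitem[Koc20]{Koc20} J. Kocik, \emph{Spinors, lattices, and classification of integral Apollonian disk packings}, arXiv:2001.05866.

\bibitem[Sar07]{Sar07} P. Sarnak, \emph{Letter to J. Lagarias about integral Apollonian packings}, 2007.

\bibitem[Sta18]{Sta18} K. E. Stange, \emph{Visualising the arithmetic of imaginary quadratic fields}, Int. Math. Res. Not. (2018), 3908--3938; arXiv:1410.0417.

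\bibitem[Vin14]{Vin14} I. Vinogradov, \emph{Effective bisector estimate with application to Apollonian circle packings}, Int. Math. Res. Not. (2014), 3217--3262.

\bibitem[Zha18]{Zha18} X. Zhang, \emph{On the local-global principle for integral Apollonian 3-circle packings}, J. Reine Angew. Math. \textbf{737} (2018), 71--110.

\end{thebibliography}

\end{document}
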